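# Dimension-Free Manifold Reconstruction and Reifenberg's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reconstruction of a $d$-dimensional submanifold $M\subset\mathbb R^D$, up to ambient isotopy, from a cloud of $n$ points. In arbitrary codimension, the known algorithms need a sampling density that deteriorates with $d$. We show that this loss is unnecessary. Suppose that $M$ has reach $\rho$ and that the cloud lies within Hausdorff distance $c\rho$ of $M$, where $c$ is a universal constant. We compute, in time $(nDd^d)^{O(1)}$, a smooth submanifold that is ambient isotopic to $M$ and can then be triangulated. On random samples it attains the minimax rate, with universal constants in the error bound. The underlying geometric result is that Reifenberg's theorem holds with a flatness threshold and Hölder exponents independent of both $d$ and $D$. These results rest on a local-to-global form of Kirszbraun's theorem, which we prove with reversible Markov chains.

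## 1 Introduction

Manifold reconstruction asks for an approximation of an unknown submanifold $M\subset\mathbb R^D$, with the correct topology, built from a finite sample. The basic question is how dense the sample must be compared with the reach $\rho$ of $M$.

For the homotopy type, the answer does not involve the dimension. A union of balls succeeds once the sample is $c\rho$-dense, with $c$ universal [24, 3]. A union of balls is not a $d$-manifold, however, and it does not identify the homeomorphism type of $M$. For hypersurfaces one can use its boundary [9]. In higher codimension, the methods of computational geometry [11, 7, 6, 2] remove flat simplices from a Delaunay-type complex. They need an $\varepsilon_d\rho$-dense sample, where $\varepsilon_d$ decays very fast; the explicit analysis of one such perturbation scheme [5] has constants $2^{-O(d^2)}$. Methods that describe the output by an equation [10, 16, 18] also have thresholds depending on $d$. A factor lost in the density is raised to the power $d$ in the sample size.

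In statistics, the minimax rate for the Hausdorff distance is $(\log n/n)^{2/d}$ [19, 20]. Aamari and Levrard [1] attained it with an estimator isotopic to $M$, by proving that the Tangential Delaunay Complex of [7] is stable. Their estimator inherits the threshold $\varepsilon_d$. Simpler estimators attain the rate without an isotopy guarantee [13].

The same dependence on $d$ appears in geometric measure theory. Reifenberg's theorem [26] says that a set which is $\delta$-close to a $d$-plane at every point and every small scale is a topological manifold, provided $\delta$ is small enough. David and Toro [12] construct ambient parametrizations of such sets. Edelen, Naber and Valtorta [14] obtain constants independent of $D$. Fefferman, Ivanov, Kurylev, Lassas and Narayanan [17] show that a set which is flat at a single scale is close to a smooth manifold. To our knowledge, all versions valid in arbitrary codimension have a threshold that depends on $d$. They patch local planes with partitions of unity, whose gradients grow with $d$.

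### Contribution

We remove the dependence on the dimension from both problems.

On the reconstruction side, Theorem 2 recovers $M$ up to ambient isotopy from any sample within distance $c\rho$ of it. Up to the value of $c$, this condition cannot be weakened. The error bounds for $M$ and its tangent spaces also have universal constants. Theorem 6 extends the result to manifolds that have no reach and need not be differentiable.

On the geometric side, Theorem 5 is Reifenberg's theorem for compact sets, with universal constants. Theorem 4 is its counterpart for sets that are flat at one scale.

The main tool is Theorem 7. It glues a family of locally compatible affine maps into one map, losing only a universal factor. On a finite set, the glued map solves a convex program, and this is what makes the reconstruction effective.

### Outline

Section 2 states the main results. Section 3 presents the gluing theorem. Section 4 applies it to approximations of flat sets, and Section 5 describes the algorithm. Section 6 lists some remaining questions. The proofs are collected in the appendix.

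### Notation

Throughout, $1\le d<D$. The letters $c$ and $C$ denote positive universal constants, which may change from line to line, while $c_d$ and $C_d$ may depend on $d$. We write $O(t)$ for a number, vector or operator of norm at most $Ct$. A parameter is *small* if it lies below a suitable universal constant.

Balls $B(x,t)$ are closed, $S^t$ is the closed $t$-neighborhood of a set $S$, and $d_H$ is the Hausdorff distance. Operators carry the operator norm. For a linear subspace $T$, we write $P_T$ for the orthogonal projection onto it. For subspaces of equal dimension,
$$\angle(T,T')=\|P_T-P_{T'}\|=\max_{v\in T,\,|v|=1}d(v,T').$$
A closed submanifold is compact and without boundary. The volume of the unit ball of $\mathbb R^d$ is $\omega_d$.

We use Kirszbraun's theorem [22]: a Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same constant. Composing with the projection onto a ball, we can also preserve a bound on its norm.

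## 2 Models and Main Results

### 2.1 Flat Sets

**Definition 1.** A nonempty compact set $X\subset\mathbb R^D$ is *$(\delta,r)$-flat* if every $x\in X$ lies on an affine $d$-plane $H_x=x+T_x$ such that
$$X\cap B(x,r)\subset H_x^{\,\delta r}\qquad\text{and}\qquad H_x\cap B(x,r)\subset X^{\delta r}.$$

A closed $C^2$ submanifold with reach at least $\rho$ is $(2t/\rho,t)$-flat for every $t<\rho/4$, with its tangent planes as the $H_x$ (see [15, Theorem 4.18] and [6, Section 2]). A closed $C^1$ submanifold is $(\delta,t)$-flat for all small enough $t$, whatever $\delta>0$. A finite set can be flat at one scale.

### 2.2 Statistical Model

As in [1], we observe $X_i=Y_i+Z_i$ for $1\le i\le n$. The $Y_i$ are independent, with a density at least $f_{\min}$ with respect to the volume of $M$. The perturbations are arbitrary subject to $|Z_i|\le\sigma$.

Running times are counted in the real RAM model, with elementary functions and eigenspaces available. A smooth submanifold is *computed* when we have produced an explicit equation for it.

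### 2.3 Main Results

**Theorem 2.** *Let $M\subset\mathbb R^D$ be a closed $d$-dimensional $C^2$ submanifold with reach at least $\rho$. Let $\mathcal P$ be a set of $n$ points such that*
$$\mathcal P\subset M^\sigma,\qquad M\subset\mathcal P^\varepsilon,\qquad \sigma+\varepsilon\le c\rho .$$
*Put $\eta=\sigma+\varepsilon^2/\rho$. From $\mathcal P,d,\rho,\sigma,\varepsilon$, one can compute in time $(nDd^d)^C$ a closed $C^\infty$ submanifold $\hat M$ such that*

1. *$\hat M$ is ambient isotopic to $M$;*
2. *$d_H(\hat M,M)\le C\eta$;*
3. *$\angle(T_z\hat M,T_xM)\le C\sqrt{\eta/\rho}$ whenever $z\in\hat M$ and $x$ is the point of $M$ nearest to $z$.*

*If $M$ is connected, one can also compute in time $C_d(nD)^C$ a simplicial complex satisfying 1 and 2.*

The hypotheses force $n\ge2^d$. The first running time is therefore at most $D^Cn^{C\log\log(n+16)}$, uniformly in $d$.

The constant $c$ cannot be arbitrarily large. Consider concentric spheres. The sphere of radius $2\rho$, and the union of the spheres of radii $\rho$ and $3\rho$, both have reach at least $\rho$. Both lie at distance $\rho/2$ from the union of the spheres of radii $3\rho/2$ and $5\rho/2$.

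**Corollary 3.** *In the model of Section 2.2, let $M$ be as in Theorem 2, let $n\ge2$, and put*
$$\varepsilon_n=\Big(\frac{\log n}{n f_{\min}\,\omega_d}\Big)^{1/d}.$$
*If $\sigma+\varepsilon_n\le c\rho$, then with probability at least $1-n^{-3}$ the estimator $\hat M$ is ambient isotopic to $M$ and*
$$d_H(\hat M,M)\le C\big(\sigma+\varepsilon_n^2/\rho\big).$$

The second term is the minimax rate [20]. The first is unavoidable, since a translate of $M$ by $\sigma$ can produce the same data. The bound applies as soon as $n/\log n\ge C^d/(f_{\min}\omega_d\rho^d)$. It allows noise up to $c\rho$, whereas [1] requires $\sigma$ to be at most of order $(\log n/n)^{1/d}$.

These results follow from three statements that assume no regularity.

**Theorem 4** (flatness at one scale). *Let $X$ be $(\delta,r)$-flat, with $0<\delta\le c$. There is a closed $d$-dimensional $C^\infty$ submanifold $\Sigma$ such that $d_H(\Sigma,X)\le C\delta r$ and*
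$$\angle(T_z\Sigma,T_x)\le C\delta\qquad\text{for all } z\in\Sigma,\ x\in X \text{ with } |z-x|\le r/10 .$$
*Its reach is at least $c\delta r/d^3$. If $X$ has $n$ points, $\Sigma$ can be computed from $X,d,\delta,r$ in time $(nDd^d)^C$.*

**Theorem 5** (Reifenberg's theorem with universal constants). *Let $M$ be $(\delta,t)$-flat for all $t\le r$, with $0<\delta\le c$. Then $M=g(\Sigma)$, where $\Sigma$ is a closed $d$-dimensional $C^\infty$ submanifold and $g$ is a homeomorphism of $\mathbb R^D$ isotopic to the identity. Moreover $|g-\mathrm{id}|\le C\delta r$, and*
$$c\Big(\frac{|a-b|}{r}\Big)^{1+C\delta}\le\frac{|g(a)-g(b)|}{r}\le C\Big(\frac{|a-b|}{r}\Big)^{1-C\delta}\qquad\text{whenever } |a-b|\le r .$$

**Theorem 6** (reconstruction of flat sets). *Let $M$ be as in Theorem 5, and let $\mathcal P$ be a set of $n$ points with $d_H(\mathcal P,M)\le\delta r$. From $\mathcal P,d,\delta,r$, one can compute in time $(nDd^d)^C$ a closed $C^\infty$ submanifold $\hat M$ that is ambient isotopic to $M$ and satisfies $d_H(\hat M,M)\le C\delta r$. Each $T_z\hat M$ makes an angle at most $C\delta$ with the plane of $M$ at scale $r$ at a point nearest to $z$.*

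*If $M$ is connected, a simplicial complex with the same isotopy and distance guarantees can be computed in time $C_d(nD)^C$.*

## 3 Gluing Affine Maps

**Theorem 7** (gluing). *Let $Y\subset\mathbb R^D$ be any set. For each $y\in Y$, let $\ell_y:\mathbb R^D\to\mathbb R^{D'}$ be an affine map with linear part $A_y$. Assume that, for all $y,y'\in Y$ with $|y-y'|\le1$,*
$$\|A_y-A_{y'}\|\le\delta,\qquad|\ell_y(y')-\ell_{y'}(y')|\le\delta .$$
*Then there is a map $V:Y\to\mathbb R^{D'}$ such that, for all $y,y'\in Y$ with $|y-y'|\le1$,*
$$|V(y)-\ell_y(y)|\le C\delta,\qquad|V(y')-V(y)-A_y(y'-y)|\le C\delta\,|y'-y| .$$

On a single unit ball the $A_y$ are almost equal, and the statement follows from Kirszbraun's theorem. The difficulty is that $A_y$ may drift arbitrarily far over long distances.

We never patch local solutions. The conclusion is a system of convex inequalities, so it suffices to satisfy each weighted average of them. The weights define a reversible Markov chain on $Y$. The weighted error is controlled by the second moment of a sum along the trajectories of this chain. We split that sum into a forward and a backward martingale, and freeze $A_y$ at the starting point of each. Only orthogonality of martingale increments is needed, so the dimension plays no role.

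Passing from Lipschitz extension to reversible chains is Ball's idea [4]. The forward–backward decomposition is due to Lyons and Zheng [23], and was brought to extension problems by Naor, Peres, Schramm and Sheffield [25]. The resolvent identity in the proof is of the kind used by Kipnis and Varadhan [21]. What we add is the treatment of a varying linear part.

## 4 Stability Results

### 4.1 Sheets

Let $X$ be $(\delta,r)$-flat with $\delta$ small, and fix its planes. We rescale so that $r=100$. Definitions at another scale are obtained by rescaling back.

For $y\in X^1$, choose a nearest point $x(y)\in X$, and put
$$T_y=T_{x(y)},\qquad \Pi_y=I-P_{T_y},\qquad \ell_y(z)=\Pi_y\big(z-x(y)\big).$$
For $x\in X$, the orthogonal projection onto $H_x$ is $P_xz=z-\ell_x(z)$.

**Definition 8.** Let $\delta\le\theta\le1$ and $0\le s\le1/10$. A set $Z\subset\mathbb R^D$ is

- *$\theta$-tangent* if $Z\subset X^\theta$ and $|\Pi_z(z'-z)|\le\theta|z'-z|$ for all $z,z'\in Z$ with $|z-z'|\le1$;
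- *$s$-complete* if, for all $x\in X$ and $u\in H_x\cap B(x,1)$, some $z\in Z\cap B(x,2)$ satisfies $|P_xz-u|\le s$;
- a *$\theta$-sheet* of $X$ if it is compact, $\theta$-tangent and $0$-complete.

When $\theta$ is small, a $\theta$-sheet is locally a Lipschitz graph over the planes $H_x$, and lies at Hausdorff distance $O(\theta)$ from $X$.

### 4.2 Straightening

**Proposition 9.** *There are universal constants $K,K_1\ge1$ with the following properties. Let $Z$ be $\theta$-tangent, with $\theta$ small. The convex system*
$$|V(z)-\ell_z(z)|\le K\delta,\qquad|V(z')-V(z)-\Pi_z(z'-z)|\le K\delta|z'-z|\qquad(z,z'\in Z,\ |z-z'|\le1)\tag{1}$$
*has a solution, even with $K/2$ in place of $K$. Every solution $V$ is $C\theta$-Lipschitz and bounded by $C\theta$. The set $(\mathrm{id}-V)(Z)$ is $K_1\delta$-tangent, and it is $2s$-complete if $Z$ is $s$-complete.*

The constant $K_1$ does not depend on $\theta$. Any operation that worsens $\theta$ by a universal factor can thus be repeated indefinitely, provided we straighten after each use. Applied to halving the scale, this gives Reifenberg's iteration [26, 12].

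**Proposition 10.** *Let $M$ be $(\delta,t)$-flat for all $t\le r$, with $\delta$ small. Let $\Sigma$ be a $\delta$-sheet of $M$ at scale $r$. Then $M=g(\Sigma)$ for a homeomorphism $g$ with the properties listed in Theorem 5.*

## 5 Plane Estimation and Reconstruction Procedure

### 5.1 Estimating the Planes

Local PCA can lose a factor $\sqrt d$ in the angle. We instead build each plane one direction at a time, and correct it by a convex program after each step.

**Lemma 11.** *Let $W\subset B(0,1)$ have $n$ points, and let $0<\delta\le10^{-3}$. Suppose that some $d$-dimensional linear subspace $T$ satisfies $W\subset T^\delta$ and $T\cap B(0,1/2)\subset W^{1/4}$. Then one can compute $\hat T$ with $\angle(\hat T,T)\le30\delta$, in time polynomial in $n$, $D$, $(2d)^d$ and $\log(1/\delta)$.*

### 5.2 Refining and Smoothing

**Lemma 12.** *Let $Z$ be finite, $\theta$-tangent and $s$-complete, with $\theta$ small and $s>0$. For each $z\in Z$, take an $(s/20)$-dense finite subset of the disc $z+(T_z\cap B(0,2s))$. Let $Y$ be a maximal $(s/20)$-separated subset of the union of these sets. Then $Y$ is $C\theta$-tangent and $(s/4)$-complete.*

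**Proposition 13.** *Let $Z$ be finite, $K_1\delta$-tangent and $(\delta/d^3)$-complete. Then $Z$ determines, through the explicit equation (9) of Appendix C, a $C\delta$-sheet $\Sigma$ of $X$. This sheet is a closed $C^\infty$ submanifold with reach at least $c\delta/d^3$.*

Given a finite flat set $X$, the procedure is as follows.

1. Estimate the planes $H_x$ by Lemma 11.
2. Let $Z$ be a maximal $(1/20)$-separated subset of $X$, and put $s=1/10$.
3. While $s>\delta/d^3$: form the set $Y$ of Lemma 12, solve (1) on $Y$, and replace $Z$ by $(\mathrm{id}-V)(Y)$ and $s$ by $s/2$.
4. Return the submanifold of Proposition 13.

Step 4 uses a partition of unity and a spectral projection, as in [16, 17]. By then the local pieces agree so closely that the factors of $d$ do no harm.

### 5.3 Triangulating

The output has positive reach and can be sampled as densely as we wish. We can therefore apply the following known result to it.

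**Theorem 14** ([7] and [1, Sections 3.2 and 4.2]). *There is $\varepsilon_d>0$ such that the following holds. Let $\Sigma$ be a closed connected $d$-dimensional submanifold with reach at least $\rho'$, and let $\varepsilon'\le\varepsilon_d\rho'$. Let $\mathcal Q$ be an $\varepsilon'$-separated set with $\Sigma\subset\mathcal Q^{2\varepsilon'}$, lying within $\varepsilon'^2/(1140\rho')$ of $\Sigma$. Suppose that the tangent spaces of $\Sigma$ at the points nearest to those of $\mathcal Q$ are known within angle $\varepsilon'/(2280\rho')$.*

*Then a weighted Tangential Delaunay Complex of $\mathcal Q$ is ambient isotopic to $\Sigma$ and lies within Hausdorff distance $C_d\varepsilon'^2/\rho'$ of it. It can be computed in time $C_dD|\mathcal Q|^2$.*

The vertices of the resulting complex are computed points, not points of the original sample.

## 6 Conclusion

Up to a universal factor, the sampling density that yields the homotopy type of a submanifold also suffices to reconstruct it up to ambient isotopy. Likewise, the flatness needed in Reifenberg's theorem does not depend on the dimension.

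Three questions remain. First, we have not optimized $c$. Second, the factor $d^{O(d)}$ in the running time might be avoidable if only an equation for $\hat M$ is wanted. Third, our bound on the reach of $\hat M$ depends on $d$. We do not know whether, under the hypotheses of Theorem 2, a submanifold of reach $c\rho$ can be computed as efficiently.

## A Gluing Theorem

We prove Theorem 7, assuming $\delta>0$. The constraints on $V$ are closed and confine each $V(y)$ to a compact ball. By Tychonoff's theorem, we may assume that $Y$ is finite.

An *edge* is an ordered pair $(y,y')$ with $0<|y-y'|\le1$. Put $V_0(y)=\ell_y(y)$, and define on edges
$$\omega(y,y')=\tfrac12(A_y+A_{y'})(y'-y),\qquad\alpha(y,y')=V_0(y')-V_0(y)-\omega(y,y').$$
Both functions are antisymmetric. Write $\nabla G(y,y')=G(y')-G(y)$. Since $|\omega(y,y')-A_y(y'-y)|\le\delta|y'-y|$, it suffices to find $G$ such that
$$|G(y)|\le C\delta,\qquad|(\alpha+\nabla G)(y,y')|\le C\delta|y'-y| \tag{2}$$
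at all points and on all edges. We then take $V=V_0+G$.

### A.1 Reduction to a Reversible Chain

Consider weights $v_y>0$ on points and symmetric weights $w_{yy'}\ge0$ on edges, normalized so that
$$\pi(y)=v_y+\sum_{y'}w_{yy'}|y'-y|^2$$
is a probability on $Y$. We will show that, for all such weights, some $G$ satisfies
$$\sum_yv_y|G(y)|^2+\sum_{(y,y')}w_{yy'}|(\alpha+\nabla G)(y,y')|^2\le C_0\delta^2, \tag{3}$$
with $C_0$ universal.

This implies (2). Indeed, the functions $|G(y)|^2$ and $|(\alpha+\nabla G)(y,y')|^2/|y'-y|^2$ are nonnegative and convex in $G$. If no $G$ made them all smaller than $3C_0\delta^2$, the separation theorem would give a convex combination of them that is at least $3C_0\delta^2$ for every $G$. Symmetrizing its coefficients and averaging them with the uniform ones would contradict (3).

Let $(\xi_t)_{t\ge0}$ be the continuous-time Markov chain on $Y$ with jump rates $q(y,y')=w_{yy'}/\pi(y)$, started from $\pi$. It is stationary and reversible, its jumps have length at most $1$, and
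$$\sum_{y'}q(y,y')|y'-y|^2\le1\qquad\text{for all }y. \tag{4}$$
For a function $\beta$ on edges, let $S_t^\beta$ be the sum of $\beta(\xi_{s-},\xi_s)$ over the jump times $s\le t$.

Let $\tau$ be an independent exponential time with mean $1$, and put $G(y)=\mathbb E[S^\alpha_\tau\mid\xi_0=y]$. By the Markov property, the conditional expectation of $S_\tau^\alpha$ given the past up to time $t$ equals $S_t^\alpha+G(\xi_t)$ if $t<\tau$, and $S_\tau^\alpha$ otherwise.

This martingale starts at $G(\xi_0)$ and has finite variation. It jumps by $\alpha+\nabla G$ at each jump of the chain before $\tau$, and by $-G(\xi_\tau)$ at time $\tau$. Adding the expected squares of the initial value and of the jumps gives
$$\mathbb E|S_\tau^\alpha|^2=2\sum_y\pi(y)|G(y)|^2+\sum_{(y,y')}w_{yy'}|(\alpha+\nabla G)(y,y')|^2 .$$
Since $v_y\le\pi(y)$, inequality (3) follows once we prove
$$\mathbb E|S_t^\alpha|^2\le C\delta^2(1+t)^5\qquad\text{for all }t>0. \tag{5}$$

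### A.2 Forward and Backward Martingales

Fix $t$. For an antisymmetric function $\beta$ on edges, put
$$m_s^\beta=S_s^\beta-\int_0^s\sum_{y'}q(\xi_u,y')\,\beta(\xi_u,y')\,du .$$
This is a martingale. We write $m_s$ when $\beta(y,y')=y'-y$.

A bar will denote the same object built from the reversed path $\bar\xi_s=\xi_{(t-s)-}$, which has the same law on $[0,t]$. Reversal changes the sign of the sum over jumps and preserves the integral. Hence
$$2S_t^\beta=m_t^\beta-\bar m_t^\beta,\qquad 2(\xi_{s'}-\xi_s)=(m_{s'}-m_s)-(\bar m_{t-s}-\bar m_{t-s'}), \tag{6}$$
where the second identity holds when $s<s'$ are not jump times.

*The path does not wander far.* Put $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $|m_s-m_{\tau_j}|\ge1/2$. By (4), increments of $m$ over a duration $u$ have conditional second moment at most $u$. Doob's inequality gives
$$\mathbb P\big(\tau_{j+1}-\tau_j\le1/8\ \big|\ \text{past up to }\tau_j\big)\le1/2 .$$
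Let $J$ be the number of $j\ge1$ with $\tau_j\le t$. It is stochastically dominated by the number of fair coin tosses needed to obtain $\lfloor8t\rfloor+1$ heads. Putting $N=J+\bar J+1$, we get
$$\mathbb EN^4\le C(1+t)^4,\qquad|\bar m_t|\le2N .$$

The times $\tau_j$ and $t-\bar\tau_j$ cut $[0,t]$ into at most $N$ intervals. Inside each of them, the two martingales vary by at most $1$, and so does $\xi$, by (6). At a cut, $\xi$ moves by at most $1$. Thus $\xi_0$ is joined to every $\xi_s$, $s\le t$, by a chain in $Y$ with at most $2N$ steps of length at most $1$. Summing the hypotheses of the theorem along such chains gives
$$\sup_{s\le t}\|A_{\xi_s}-A_{\xi_0}\|\le2N\delta,\qquad\big|V_0(\xi_t)-V_0(\xi_0)-A_{\xi_0}(\xi_t-\xi_0)\big|\le6N^2\delta. \tag{7}$$

*Freezing the linear part.* Put $I=m_t^\omega-A_{\xi_0}m_t$. Given $\xi_0$, this is the compensated sum of the jumps $\omega(y,y')-A_{\xi_0}(y'-y)$. Such a jump has norm at most $(\|A_y-A_{\xi_0}\|+\delta)|y'-y|$. By orthogonality of martingale increments, (4) and (7),
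$$\mathbb E|I|^2\le\mathbb E\int_0^t\big(\|A_{\xi_s}-A_{\xi_0}\|+\delta\big)^2ds\le9\delta^2t\,\mathbb EN^2 .$$
The reversed quantity $\bar I=\bar m_t^\omega-A_{\xi_t}\bar m_t$ has the same law as $I$. By (6),
$$2S_t^\omega-2A_{\xi_0}(\xi_t-\xi_0)=I-\bar I-(A_{\xi_t}-A_{\xi_0})\,\bar m_t .$$
Since $S_t^\alpha=V_0(\xi_t)-V_0(\xi_0)-S_t^\omega$, the bounds (7) yield
$$|S_t^\alpha|\le8N^2\delta+\tfrac12\big(|I|+|\bar I|\big).$$
This proves (5), and Theorem 7. ∎

## B Geometric Properties of Sheets

In this appendix, $X$ is $(\delta,100)$-flat and $\delta\le\theta$ are small.

### B.1 Planes and Graphs

**Lemma 15.**

*(a) Let $X'$ be $(\delta,r')$-flat, with $50\le r'\le100$ and $d_H(X,X')\le100\delta$. If $x\in X$, $x'\in X'$ and $|x-x'|\le30$, then $d(x',H_x)\le C\delta$ and $\angle(T_x,T'_{x'})\le C\delta$.*

*(b) If $y,y'\in X^1$ and $|y-y'|\le20$, then $\|\Pi_y-\Pi_{y'}\|\le C\delta$, and $|\ell_y-\ell_{y'}|\le C\delta$ on $B(y,20)$.*

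*(c) If $Z$ is $\theta$-tangent and $x\in X$, then $Z\cap B(x,10)$ lies on the graph of a map $g_x:H_x\to T_x^\perp$ that is $C\theta$-Lipschitz and bounded by $C\theta$.*

*Proof.* (a) For $v\in T'_{x'}$ with $|v|\le1$, the point $x'+v$ is within $C\delta$ of $X'$. It is therefore within $C\delta$ of $X\cap B(x,100)$, and so of $H_x$. Apply this to $v=0$ and to unit vectors.

(b) Take $X'=X$ in (a), and use the identity
$$\ell_x(z)-\ell_{x'}(z)=(\Pi_x-\Pi_{x'})(z-x')+\Pi_x(x'-x).$$

(c) By (b), $|\ell_x|\le C\theta$ on $Z\cap B(x,10)$. Two points $z,z'$ of this set satisfy $|\Pi_x(z-z')|\le C\theta|z-z'|$. This follows from tangency and (b) if $|z-z'|\le1$, and from the bound on $\ell_x$ otherwise. Now apply Kirszbraun's theorem. ∎

By (c), the part of a $\theta$-sheet in $B(x,2)$ that lies above $H_x\cap B(x,1)$ is exactly the graph of $g_x$ over that disc. In particular, the sheet is at Hausdorff distance $O(\theta)$ from $X$.

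**Lemma 16.** *Let $Z$ be $\theta$-tangent and $s$-complete. Let $\nu:Z\to\mathbb R^D$ be $\theta$-Lipschitz and bounded by $\theta$. Let $u\in X^\theta$, and let $T$ be a $d$-dimensional subspace with $\angle(T,T_u)\le\theta$. Then some $z\in Z$ satisfies*
$$|P_T(z+\nu(z)-u)|\le2s,\qquad|z-u|\le2s+C\theta .$$

*Proof.* Put $x=x(u)$, and extend $\nu$ to $\mathbb R^D$ with the same bounds. For $a\in T_x$, put $\gamma(a)=x+a+g_x(x+a)$.

The restriction of $P_T$ to $T_x$ is invertible, with inverse of norm at most $2$. The equation $P_T\big(\gamma(a)+\nu(\gamma(a))-u\big)=0$ is therefore a fixed point equation for a map of $T_x$ that is $C\theta$-Lipschitz and bounded by $C\theta$. It has a solution with $|a|\le C\theta$.

By completeness, some $z\in Z\cap B(x,2)$ satisfies $|P_xz-(x+a)|\le s$. This point lies on the graph of $g_x$, so $|z-\gamma(a)|\le(1+C\theta)s$. Both bounds follow. ∎

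**Lemma 17.** *With $X'$ as in Lemma 15(a), every $\theta$-sheet of $X$ at scale $100$ is a $C\theta$-sheet of $X'$ at scale $r'$.*

*Proof.* Tangency follows from Lemma 15(a). For completeness, let $x'\in X'$ and $u\in H'_{x'}\cap B(x',r'/100)$. Then $u\in X^{C\delta}$ and $\angle(T'_{x'},T_u)\le C\delta$. Apply Lemma 16 with $\nu=0$, $s=0$, $T=T'_{x'}$, and $C\theta$ in place of $\theta$. ∎

### B.2 Proof of Proposition 9

By Lemma 15(b), the maps $(\ell_z)_{z\in Z}$ satisfy the hypotheses of Theorem 7, with $C\delta$ in place of $\delta$. This gives $K$ and the existence of a solution.

Let $V$ solve (1). Then $|V|\le\theta+K\delta$, and $|V(z')-V(z)|\le(\theta+K\delta)|z'-z|$ when $|z-z'|\le1$. The first bound handles more distant pairs, so $V$ is $C\theta$-Lipschitz. We take $\theta$ small enough that this constant is at most $1/2$.

Write $\tilde z=z-V(z)$. This point is within $K\delta$ of $P_{x(z)}z$, which lies in $H_{x(z)}\cap B(x(z),1)$. Hence $\tilde z\in X^{C\delta}$.

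Suppose that $|\tilde z-\tilde z'|\le1$, and note that $|\tilde z-\tilde z'|\ge|z-z'|/2$. If $|z-z'|\le1$, then (1) gives
$$\tilde z'-\tilde z=(I-\Pi_z)(z'-z)+O(\delta|z'-z|).$$
Since $\Pi_{\tilde z}=\Pi_z+O(\delta)$, we obtain $|\Pi_{\tilde z}(\tilde z'-\tilde z)|\le C\delta|\tilde z'-\tilde z|$. If $|z-z'|>1$, then $|\tilde z-\tilde z'|\ge1/2$, and the same bound holds because both points are within $C\delta$ of $H_{x(\tilde z)}$. None of these constants involves $\theta$, which gives $K_1$.

Finally, let $x\in X$ and $u\in H_x\cap B(x,1)$. Apply Lemma 16 with $\nu=-V$, $T=T_x$, and $C\theta$ in place of $\theta$. It gives a point $\tilde z$ with $|P_x\tilde z-u|\le2s$ and $|\tilde z-x|\le1+2s+C\theta\le2$. ∎

### B.3 Proof of Proposition 10

Rescale so that $r=1$, and put $\Sigma_0=\Sigma$. We construct sets $\Sigma_k$ that are $K_2\delta$-sheets of $M$ at scale $2^{-k}$, where $K_2$ is universal.

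Given $\Sigma_k$, let $V_k$ be given by Proposition 9 at scale $2^{-k}$, and put $\Sigma_{k+1}=(\mathrm{id}-V_k)(\Sigma_k)$. This is a $K_1\delta$-sheet at scale $2^{-k}$. By Lemma 17, it is a $CK_1\delta$-sheet at scale $2^{-k-1}$. The induction thus closes with $K_2=CK_1$, provided $\delta$ is small.

Extend $V_k$ to $\mathbb R^D$ so that it is $C\delta$-Lipschitz and bounded by $C\delta2^{-k}$. Each map $\mathrm{id}-tV_k$, $0\le t\le1$, is then a homeomorphism. Put $g_0=\mathrm{id}$ and $g_{k+1}=(\mathrm{id}-V_k)\circ g_k$. The $g_k$ converge uniformly to a continuous map $g$, with $|g-g_k|\le C\delta2^{-k}$. Since $g_k(\Sigma)=\Sigma_k$ and $d_H(\Sigma_k,M)\to0$, we have $g(\Sigma)=M$.

Let $0<|a-b|\le1$ and $t_k=|g_k(a)-g_k(b)|$. Then $2^{-C\delta k}\le t_k/t_0\le2^{C\delta k}$. Let $k$ be the first index with $t_k\ge2^{-k}$. Then $t_k\le4\cdot2^{-k}$, and therefore
$$\tfrac12\,2^{-k}\le|g(a)-g(b)|\le5\cdot2^{-k},\qquad 2^{-k(1+C\delta)}\le t_0\le4\cdot2^{-k(1-C\delta)} .$$
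Eliminating $k$ gives the Hölder bounds.

These bounds and $|g-\mathrm{id}|\le C\delta$ show that $g$ is injective and proper. It is onto by Brouwer's theorem, so it is a homeomorphism. Running the isotopy $(\mathrm{id}-tV_k)\circ g_k$ during the time interval $[1-2^{-k},1-2^{-k-1}]$, for each $k$, joins the identity to $g$. ∎

## C The Reconstruction Procedure

Each convex program below has a bounded set of solutions, and has a solution with explicit slack in its inequalities. The ellipsoid method [8] solves it in time polynomial in its size and in the logarithm of the inverse slack.

### C.1 Proof of Lemma 11

For each unit vector $v\in T$, some $w\in W$ satisfies $\langle w,v\rangle\ge1/4$. Hence $P_T(\operatorname{conv}W)$ contains $T\cap B(0,1/4)$. Every point of this ball is thus within $\delta$ of $\operatorname{conv}W$. Also, $\operatorname{conv}W\subset T^\delta$.

Starting from $E_0=\{0\}$, we construct subspaces $E_k$ of dimension $k$ whose unit vectors lie within $30\delta$ of $T$. The output is $\hat T=E_d$.

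Let $k<d$. Some unit vector of $T$ is orthogon to $E_k$, so the point $w\in W$ farthest from $E_k$ is at distance at least $1/4$ from it. The unit vector along $w-P_{E_k}w$ is therefore within $4(\delta+30\delta)$ of $T$. Consequently, all unit vectors of $E'=E_k+\mathbb Rw$ lie within $150\delta$ of $T$.

Take a $(1/2)$-dense subset $\mathcal N$ of the unit sphere of $E'$, of size $(2d)^{O(d)}$. Find a linear map $L:E'\to\mathbb R^D$ such that
$$\|L-\mathrm{id}\|\le200\delta,\qquad d(Lv/4,\operatorname{conv}W)\le2\delta\quad\text{for all }v\in\mathcal N .$$
This is a convex program, and $L=P_T$ satisfies it with slack $\delta$.

Any solution has $d(Lv,T)\le12\delta$ on $\mathcal N$, hence $\|(I-P_T)L\|\le24\delta$. Since $|Lv|\ge\frac45|v|$, the subspace $E_{k+1}=L(E')$ has the required property. ∎

### C.2 Proof of Lemma 12

Write points of $Y$ as $y=z+v$, with $z\in Z$, $v\in T_z$ and $|v|\le2s$. Such a point is within $\theta$ of $H_{x(z)}\cap B(x(z),2)$, so $Y\subset X^{C\theta}$.

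Let $y'=z'+v'$ be another point of $Y$, with $|y-y'|\le1$. Separation gives $s\le20|y-y'|$, so $|z-z'|\le81|y-y'|$. By Lemma 15,
$$|\Pi_y(y-y')|\le C\theta|z-z'|+C\delta s\le C\theta|y-y'| .$$

Now let $x\in X$ and $u\in H_x\cap B(x,1)$, and choose $z\in Z\cap B(x,2)$ with $|P_xz-u|\le s$. For $v=P_{T_z}(u-P_xz)$, we have $|P_x(z+v)-u|\le C\delta s$. Some $y\in Y$ lies within $s/10$ of $z+v$. It satisfies $|P_xy-u|\le s/4$ and $y\in B(x,2)$. ∎

### C.3 Proof of Proposition 13

Put $s=\delta/d^3$ and $\lambda=\delta/d$. Let $\mathcal C$ be a maximal $(1/20)$-separated subset of $X$. Projecting onto a plane $H_x$ and comparing volumes shows that any unit ball contains at most $C^d$ points of $\mathcal C$.

*Weights.* Let $\kappa$ be a large universal multiple of $d$. For $p\in\mathcal C$ and $|z-p|<1/2$, put
$$a_p(z)=(1-4|z-p|^2)^{-1},\qquad\psi_p(z)=e^{-\kappa a_p(z)},$$
and let $\psi_p=0$ elsewhere.

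On $X^{1/20}$ we have $\sum_p\psi_p\ge e^{-1.05\kappa}$. For $j=1,2$, we have $\|D^j\psi_p\|\le C\kappa^ja_p^{2j}e^{-\kappa a_p}$. This is at most $C\kappa^j\psi_p$ where $a_p\le2$, and at most $C\kappa^je^{-2\kappa}$ elsewhere. Choose $\kappa$ so that $C^de^{-2\kappa}\le e^{-1.05\kappa}$. The functions $\chi_p=\psi_p/\sum_{p'}\psi_{p'}$ then satisfy
$$\sum_p\|D^j\chi_p\|\le Cd^j\qquad\text{on }X^{1/20},\quad j=1,2. \tag{8}$$

*Local graphs.* For $p\in\mathcal C$, let $g_p$ be the map of Lemma 15(c). It is used only in the analysis.

Partition $H_p$ into cubes of diameter $s$, and define a step function $h_p$ as follows. On a cube whose center $u$ lies in $B(p,1)$, put $h_p=\ell_p(z)$ for some $z\in Z\cap B(p,2)$ with $|P_pz-u|\le s$. On the other cubes, put $h_p=0$. Then $|h_p-g_p|\le C\delta s$ on $H_p\cap B(p,0.9)$.

Fix a $C^\infty$ probability density on $\mathbb R$, supported in $[-1,1]$, with an elementary primitive. Dilate it by the factor $ds$, and let $\varphi$ be the product of $d$ copies of it along the axes of the cubes. The kernel $\varphi$ is supported in a ball of radius $d^{3/2}s\le\lambda$. Its directional derivatives of order $j=1,2$ have $L^1$ norm at most $C(\sqrt d\,s)^{-j}$.

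Put $f_p=h_p*\varphi$, which is an explicit finite sum. Writing $f_p=g_p*\varphi+(h_p-g_p)*\varphi$, we obtain on $H_p\cap B(p,0.8)$
$$|f_p-g_p|\le C\delta\lambda,\qquad\|Df_p\|\le C\delta,\qquad\|D^2f_p\|\le C\delta/s=Cd^3 .$$

*The equation.* Put
$$U_p(z)=\ell_p(z)-f_p(P_pz),\qquad U=\sum_p\chi_pU_p .$$
Let $\hat\Pi(z)$ be the spectral projection of $\sum_p\chi_p(z)\Pi_p$ for the eigenvalues above $1/2$. Define
$$F(z)=\hat\Pi(z)U(z),\qquad\Sigma=\{z\in Z^{2\lambda}:F(z)=0\}. \tag{9}$$

Fix $z_0\in Z$ and $x\in X\cap B(z_0,3)$, and work in $B(z_0,10\lambda)$. There, $\sum_p\chi_p\Pi_p=\Pi_x+O(\delta)$. The resolvent formula for $\hat\Pi$ and (8) give
$$\hat\Pi=\Pi_x+O(\delta),\qquad\|D^j\hat\Pi\|\le Cd^j\quad(j=1,2).$$
Consider any $p$ such that the support of $\chi_p$ meets this ball. The point $z_0$ lies on the graph of $g_p$, so
$$|U_p(z_0)|\le C\delta\lambda,\qquad DU_p=\Pi_x+O(\delta),\qquad|U_p|\le C\lambda .$$
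Using (8) and $d\lambda=\delta$, we conclude that
$$|F(z_0)|\le C\delta\lambda,\qquad DF=\Pi_x+O(\delta),\qquad\|D^2F\|\le Cd^3 .$$

The map $\Pi_x$ is injective on the range of $\hat\Pi(z)$, so $F(z)=0$ if and only if $\Pi_xF(z)=0$. For $a\in T_x$ with $|a|\le5\lambda$, consider
$$e\longmapsto e-\Pi_xF(z_0+a+e). \tag{10}$$
This is a $C\delta$-contraction of $T_x^\perp\cap B(0,5\lambda)$, with values in $B(0,C\delta\lambda)$. Hence the zeros of $F$ in the cylinder $\{z_0+a+e:|a|,|e|\le5\lambda\}$ form the graph of a map $a\mapsto e(a)$. By the implicit function theorem, this map is $C^\infty$, and
$$|e|\le C\delta\lambda,\qquad\|De\|\le C\delta,\qquad\|D^2e\|\le Cd^3. \tag{11}$$

*The set $\Sigma$ is a sheet.* It is compact and contained in $X^{C\delta}$.

Let $x\in X$ and $u\in H_x\cap B(x,1)$. Choose $z_0\in Z\cap B(x,2)$ with $|P_xz_0-u|\le s$. By (11), there is a zero of $F$ above $u$ within $2\lambda$ of $z_0$. Thus $\Sigma$ is $0$-complete.

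Let $z,z'\in\Sigma$ with $|z-z'|\le1$. Choose $z_0,z_0'\in Z$ within $2\lambda$ of them, and take $x=x(z)$. If $|z-z'|\le\lambda$, both points lie in the cylinder around $z_0$, and (11) gives $|\Pi_x(z-z')|\le C\delta|z-z'|$. Otherwise, (11) and Lemma 15(c) give
$$|\Pi_x(z-z')|\le C\delta|z_0-z_0'|+C\delta\lambda\le C\delta|z-z'| .$$
So $\Sigma$ is a $C\delta$-sheet.

*Regularity.* Near each of its points, $\Sigma$ is a graph over an open subset of some $H_x$, and is contained in a graph satisfying (11). The two graphs coincide locally, so $\Sigma$ is a closed $C^\infty$ submanifold.

For $z,z'\in\Sigma$, the distance from $z'-z$ to $T_z\Sigma$ is at most $Cd^3|z-z'|^2$ if $|z-z'|\le\lambda$. Otherwise it is at most $|z-z'|^2/\lambda$. By Federer's criterion [15, Theorem 4.18], the reach of $\Sigma$ is at least $c\delta/d^3$. ∎

## D Proofs of the Main Results

### D.1 Flat Sets

*Proof of Theorem 4.* Rescale so that $r=100$, and run steps 2–4 of Section 5.2.

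The initial set $Z$ is $C\delta$-tangent and $(1/10)$-complete. By Lemma 12 and Proposition 9, each round produces a $K_1\delta$-tangent set and halves $s$. The parameter $\theta$ given to these two statements stays below a fixed universal multiple of $\delta$, so they apply in every round. Proposition 13 then gives a smooth $C\delta$-sheet $\Sigma$ with the stated reach. The bounds on distances and angles follow from Lemma 15 and (11).

Suppose now that $X$ has $n$ points. A disc of radius $r$ is covered by $n$ balls of radius $\delta r$, so $n\ge\delta^{-d}$.

Apply Lemma 11 to $W=(X\cap B(x,r)-x)/r$ for each $x\in X$. With the estimated planes, $X$ is $(C\delta,r)$-flat, and we run the procedure with this value in place of $\delta$.

In each round, $Y$ is $(s/20)$-separated and $C\delta$-tangent. Projecting onto the planes $H_x$ gives $|Y|\le n(C/s)^d$, where $s\ge c\delta/d^3$. The number of rounds is $O(\log(d/\delta))$. Each $f_p$ is a sum over $(d/\delta)^{O(d)}$ cubes. All these numbers are at most $(nd^d)^C$, and system (1) has slack at least $c\delta s$. This proves the bound on the running time. ∎

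*Proof of Theorem 5.* The construction above gives a smooth $C\delta$-sheet of $M$ at scale $r$. Apply Proposition 10 with $C\delta$ in place of $\delta$. ∎

*Proof of Theorem 6.* Through each point of $\mathcal P$, take the plane parallel to that of $M$ at scale $r$ at a nearest point. This shows that $\mathcal P$ is $(6\delta,r/2)$-flat.

The procedure, applied to $\mathcal P$, returns a smooth $C\delta$-sheet $\hat M$ of $\mathcal P$ at scale $r/2$. By Lemma 17, $\hat M$ is also a $C\delta$-sheet of $M$ at scale $r/2$. By Proposition 10, it is ambient isotopic to $M$. The bounds on distances and angles follow from Lemma 15.

If $M$ is connected, so is $\hat M$. In the units of Appendix C, $\hat M$ has reach at least $\rho'=c\delta/d^3$. Take $\varepsilon'=c_d\rho'$, with $c_d$ small enough that Theorem 14 applies with error at most $\delta$.

Let $u$ range over fine grids in the discs $H_x\cap B(x,1)$. The iteration (10) converges geometrically to the point of $\hat M$ above $u$, and $DF$ gives the tangent space there. We thus obtain, to any required accuracy, an $\varepsilon'$-dense sample of $\hat M$ together with tangent spaces. Its size is at most $C_dn\delta^{-d}\le C_dn^C$. Extract a maximal $\varepsilon'$-separated subset and apply Theorem 14. ∎

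### D.2 Submanifolds with Positive Reach

*Proof of Theorem 2.* Put $r=100\sqrt{\eta\rho}$ and $\delta=2r/\rho$. Then $\delta$ is small, $\varepsilon\le r/100$ and $\sigma\le\delta r$. The manifold $M$ is $(\delta,t)$-flat for all $t\le r$, with its tangent planes.

The sample may be as far as $\varepsilon$ from some points of $M$, which can be much larger than $\delta r$. We therefore fill its gaps first.

For $p\in\mathcal P$, let $x$ be the nearest point of $M$. The set $W=(\mathcal P\cap B(p,r)-p)/r$ and the subspace $T=T_xM$ satisfy the hypotheses of Lemma 11, with $C\delta$ in place of $\delta$. Let $\hat T_p$ be the output. The disc $p+(\hat T_p\cap B(0,r))$ lies within $C\delta r$ of $M$. Conversely, every point of $M\cap B(p,\varepsilon)$ lies within $C\delta r$ of this disc.

Replace each disc by a $\delta r$-dense grid, and let $\mathcal P'$ be the union of these grids. Then
$$d_H(\mathcal P',M)\le C\delta r,\qquad|\mathcal P'|\le n\,(C\sqrt d/\delta)^d .$$
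Apply Theorem 6 to $\mathcal P'$. Since $\delta r=2\cdot10^4\,\eta$ and $\delta=200\sqrt{\eta/\rho}$, this gives all the geometric conclusions.

It remains to compare $|\mathcal P'|$ with $n$. By flatness at scale $\sqrt{r\rho}$, a tangent disc of that radius is covered by the $n$ balls of radius $3r$ centered on $\mathcal P$. Hence $n\ge(c/\delta)^{d/2}\ge2^d$. It follows that $|\mathcal P'|\le(nd^d)^C$, and the running times are as stated. ∎

*Proof of Corollary 3.* For $x\in M$ and $t\le\rho/4$, the volume of $M\cap B(x,t)$ is at least $\omega_d(t/2)^d$ [24, Lemma 5.3].

Take $t=8\varepsilon_n$, and a maximal $t$-separated subset of $M$. The open balls of radius $t/2$ around its points are disjoint, and each has probability at least $2^d\log n/n$. The subset therefore has at most $n$ points.

The ball of radius $t$ around any of these points has probability at least $4\log n/n$. It misses all the $Y_i$ with probability at most $n^{-4}$. Thus, with probability at least $1-n^{-3}$, every point of $M$ is within $\varepsilon=16\varepsilon_n+\sigma$ of the observations.

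Apply Theorem 2 on this event, noting that $\sigma+\varepsilon^2/\rho\le C(\sigma+\varepsilon_n^2/\rho)$. ∎
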